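\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\rsym}{\R^{2\times2}_{\mathrm{sym}}}
\newcommand{\sobo}{\mathrm{W}}
\newcommand{\lebe}{\mathrm{L}}
\newcommand{\hold}{\mathrm{C}}
\newcommand{\ball}{\mathrm{B}}
\newcommand{\locc}{\mathrm{loc}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\db}{\bar\partial}
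\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title[Continuity of the stress in planar plasticity]{Continuity of the stress in planar Hencky plasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the variational problem of Hencky perfect plasticity in two dimensions, which has linear growth in the deviatoric strain, under Neumann, Dirichlet or mixed boundary conditions. We prove that its dual solution, the stress, is continuous at every interior point if the safe load condition holds and the body force is locally Lipschitz. Nothing is assumed about the solution or about the shape of the plastic zone. The classical theory places the stress in $\sobo^{1,2}_{\locc}$, which in the plane just fails to give even local boundedness.
\end{abstract}

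\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, and let $\alpha,\beta,k>0$. For $Z\in\rsym$ with trace-free part $Z^D$, the \emph{Hencky integrand} is
\begin{equation}\label{eq:F}
F(Z)\coloneqq f(|Z^D|)+\frac{(\tr Z)^2}{4\beta},\qquad
f(t)\coloneqq\begin{cases}t^2/(2\alpha)&\text{if }t\le\alpha k,\\ kt-\alpha k^2/2&\text{if }t>\alpha k.\end{cases}
\end{equation}
We fix a closed subspace $\V$ of $\sobo^{1,2}(\Omega;\R^2)$ containing $\sobo^{1,2}_0(\Omega;\R^2)$, a map $u_0\in\sobo^{1,2}(\Omega;\R^2)$ and a load potential $T_0\in\lebe^2(\Omega;\rsym)$. With $\ep(w)$ the symmetric gradient of $w$, the equilibrium of an elastic, perfectly plastic body is described by the problem
\begin{equation}\label{eq:primal}
\text{to minimise}\quad\mathfrak F[w]\coloneqq\int_\Omega\big[F(\ep(w))-T_0\cdot\ep(w)\big]\dif x\quad\text{in }u_0+\V.
\end{equation}
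The largest choice of $\V$ gives the Neumann problem and the smallest one the Dirichlet problem. Mixed problems lie in between.

Since $f$ grows linearly, \eqref{eq:primal} has in general only generalised minimisers in the space $\mathrm{BD}(\Omega)$ of maps of bounded deformation. These need not be unique, and they may jump along curves; see \cite{Tem}. The dual problem is better behaved. The conjugate of $F$ equals $\frac12\A S\cdot S$ for $|S^D|\le k$, where
\[
\A S\coloneqq\alpha S^D+\tfrac{\beta}{2}(\tr S)\operatorname{Id},
\]
and it is infinite otherwise. The fields in equilibrium with the load form the affine space
\[
\Sigma\coloneqq\Big\{S\in\lebe^2(\Omega;\rsym)\colon\int_\Omega(S-T_0)\cdot\ep(\varphi)\dif x=0\text{ for all }\varphi\in\V\Big\}.
\]

\begin{definition}[Stress]\label{def:stress}
The \emph{stress}, or \emph{dual solution}, of \eqref{eq:primal} is the minimiser $\sigma$ of
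\[
\mathfrak D[S]\coloneqq\int_\Omega\big[\tfrac12\A S\cdot S-S\cdot\ep(u_0)\big]\dif x
\]
among all $S\in\Sigma$ which satisfy the von Mises condition $|S^D|\le k$ a.e.~in $\Omega$.
\end{definition}

The subject of this paper is the regularity of $\sigma$. For the Neumann problem with integrands $f(|\nabla w|)-T_0\cdot\nabla w$ and strictly convex $f$, Beck, Bul\'\i\v cek and Gmeineder \cite{BBG} asked, in the spirit of nonlinear potential theory, how much of the regularity of $T_0$ passes to the solution. On simply connected domains they obtained a minimiser in $\sobo^{1,1}$ and a dual solution in $\sobo^{1,2}_{\locc}$. On the primal side there is a definite limit to such results. For the Dirichlet problem, bounded minimisers are Sobolev maps if the integrand is at least as elliptic as the area integrand \cite{Bil,BS,BEG}, and Gmeineder \cite{Gme} has recently shown that they can jump beyond this threshold. For strongly degenerate problems it is therefore the dual solution from which regularity can be expected. The integrand \eqref{eq:F} is the principal example: $f''$ vanishes identically for large arguments, the problem is vectorial, and only the symmetric gradient is controlled.

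\subsection{The Safe Load Condition}
Throughout, we assume
\begin{equation}\label{eq:safe}
\|T_0^D\|_{\lebe^\infty(\Omega)}<k=\lim_{t\to\infty}f(t)/t .
\end{equation}
This is the safe load condition of plasticity, and it is the counterpart of the coerciveness condition in \cite{BBG}. It makes $T_0$ admissible in Definition~\ref{def:stress}, so that $\sigma$ exists and is unique. It also bounds $\ep(w_j)$ in $\lebe^1$ along every minimising sequence $(w_j)$ of \eqref{eq:primal}. We call $u\in\mathrm{BD}(\Omega)$ a \emph{generalised minimiser} if its symmetric gradient $\mathrm Eu$ is the weak-$*$ limit of $\ep(w_j)$ for such a sequence.

\subsection{Main Result and Discussion}
For a disc $B$ we write $tB$ for the concentric disc with $t$ times its radius.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Suppose that $T_0\in\lebe^2(\Omega;\rsym)$ satisfies \eqref{eq:safe} and $\di T_0\in\sobo^{1,\infty}_{\locc}(\Omega;\R^2)$. Then the stress $\sigma$ is continuous in $\Omega$.

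More precisely, for every disc $B$ with $4B\Subset\Omega$ there are $C,d_0>0$ and $g\in\lebe^2(3B)$ such that
\begin{equation}\label{eq:modulus}
|\sigma(x)-\sigma(y)|\le C\Big(|\log d|^{-1/10}+\|g\|_{\lebe^2(\ball(x,2d^{1/4}))}\Big)
\end{equation}
for all $x,y\in B$ with $0<d\coloneqq|x-y|<d_0$.
\end{theorem}

As a consequence, the plastic strain, which is only a measure, has a continuous direction.

\begin{corollary}\label{cor:flow}
In the situation of Theorem~\ref{thm:main}, let $u$ be any generalised minimiser, and let $P\coloneqq\mathrm Eu-\A\sigma\mathscr L^2$ be its plastic strain. Then
\[
P=k^{-1}\sigma^D\,|P|\qquad\text{in }\Omega,
\]
where the right-hand side is the product of a continuous function and a measure. In particular, $P$ is supported in the relatively closed set $\{|\sigma^D|=k\}$.
\end{corollary}

We compare these statements with the literature. The basic regularity theorem for the Hencky model is $\sigma\in\sobo^{1,2}_{\locc}$. It is due to Seregin and to Bensoussan and Frehse; see \cite{FS,BeFr}, and \cite{BGM} for more general yield criteria. Seregin also showed that $\sigma$ is H\"older continuous on an open elastic set, outside of which $|\sigma^D|=k$ almost everywhere \cite[Chapter~2]{FS}. This gives no information on the plastic zone, which may have positive measure, or on its boundary.

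The earlier work closest to ours is Seregin's paper \cite{Ser} on the planar problem, which provides criteria for the local continuity of the stress. Bul\'\i\v cek and Frehse \cite{BuFr} proved $\mathrm{BMO}$ estimates for the stress, as a substitute for boundedness, and Morrey estimates for the plastic strain. For the scalar planar model, Babadjian and Francfort \cite{BF1,BF2} analysed the characteristics in the plastic zone. Assuming that zone to be convex, they obtained continuity of the stress outside at most two points. To our knowledge, neither continuity nor local boundedness of $\sigma$ has been established for the vectorial problem without conditions on the solution. Accordingly, the flow rule in Corollary~\ref{cor:flow} is usually formulated by means of a distributional pairing \cite{KT} or of a quasicontinuous representative \cite{FGM}.

The usual planar route from $\sobo^{1,2}$ to continuity is Widman's hole-filling \cite{Wid}. It works for a penalised problem with parameter $M$, but the resulting H\"older exponent is of order $M^{-1/2}$ and disappears in the limit. The reason is a change of type: the equations are elliptic in the elastic zone and hyperbolic in the plastic zone, and nothing is known about the interface. Our proof rests on Jacobian expressions which have a sign on both sides of the interface.

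Let $p$ be the mean stress, $\vt$ the angle of $\sigma^D$, $v$ the infinitesimal rotation and $\ell$ the size of the plastic strain, and neglect the body force for the moment. In the elastic zone, $p+iv$ is holomorphic. In the plastic zone, the two maps $(p\pm\vt,\,v\pm\ell)$ preserve orientation. In the sum of their Jacobians the angle $\vt$ cancels wherever $\ell=0$, and this remains true after a monotone truncation of $v\pm\ell$. It follows that the variation of $p$ along the level curves of $v$ in the elastic part of a small disc is small (Lemma~\ref{lem:level}). This yields a Hardy-type inequality with weight $|\nabla p|^2$ on the elastic zone, with a small constant that does not depend on the geometry of that zone (Lemma~\ref{lem:hardy}). With its help we show that $p\pm\vt$ satisfy an approximate maximum principle across the interface (Proposition~\ref{prop:annulus}). The error is quadratic in $\nabla\sigma$, and for this reason it can be summed over the scales $R,R^2,R^4,\dots$

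Several ingredients are classical. The functions $p\pm\vt$ are Hencky's invariants from slip-line theory, and the equations for $v\pm\ell$ are a differentiated form of Geiringer's equations; see \cite{Hill}. Bounded truncations are used as in the theory of equations with measure data \cite{BG}, and circles are selected as in the Courant--Lebesgue lemma. Our argument is confined to the interior and to two dimensions. It does not give H\"older continuity, which we leave open.

\subsection{Organisation of the Paper}
Section~\ref{sec:prelim} fixes the complex notation and recalls some facts on Jacobians. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Corollary~\ref{cor:flow} in Section~\ref{sec:flow}. The appendix, Section~\ref{sec:app}, contains proofs of two essentially known a priori estimates in the form in which we need them.

\section{Preliminaries}\label{sec:prelim}

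\subsection{General Notation}
We identify $\R^2$ with $\C$ and set $\partial=\frac12(\partial_1-i\partial_2)$ and $\db=\frac12(\partial_1+i\partial_2)$. A dot always denotes a real inner product, and $\ball(x,r)$ is an open disc. Integrals without a specified measure are taken with respect to $\mathscr L^2$.

A matrix $S\in\rsym$ is represented by the pair
\[
p=\tfrac12(S_{11}+S_{22})\in\R,\qquad s=\tfrac12(S_{11}-S_{22})+iS_{12}\in\C .
\]
Then $|S^D|=\sqrt2|s|$, $S\cdot S'=2pp'+2s\cdot s'$ and $\di S=2\db p+2\partial s$. The matrix $\ep(w)$ is represented by $(\re\partial w,\db w)$.

We use the following Sobolev--Korn inequality \cite[Chapter~II]{Tem}. If $U$ is a disc or an annulus with ratio of radii $2$, then for each $w\in\sobo^{1,2}(U;\R^2)$ there is an infinitesimal rigid motion $\varrho$ with
\begin{equation}\label{eq:korn}
\|w-\varrho\|_{\lebe^2(U)}\le c\,\|\ep(w)\|_{\lebe^1(U)} .
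\end{equation}
By scaling, $c$ is an absolute constant.

\subsection{On Jacobians}
For real functions $a,c\in\sobo^{1,2}(U)$ on an open set $U$, let $J(a,c)\coloneqq\partial_1a\,\partial_2c-\partial_2a\,\partial_1c$. This expression may be computed in any positively oriented orthonormal frame. If $\nabla a$ has compact support in $U$, then $\int_UJ(a,c)=0$. For Lipschitz functions $\eta$ with compact support we therefore have
\begin{equation}\label{eq:parts}
\int_U\eta J(a,c)=\int_UcJ(\eta,a)=\int_UaJ(c,\eta).
\end{equation}
For complex functions we put $[a,c]\coloneqq J(\re a,\im c)+J(\re c,\im a)$, so that $[a,a]=2\det\nabla a$. Polarising the identity $|\nabla a|^2=4|\partial a|^2-2\det\nabla a$ gives
\begin{equation}\label{eq:polar}
\nabla a\cdot\nabla c=4\,\partial a\cdot\partial c-[a,c].
\end{equation}

\begin{lemma}\label{lem:annuli}
Let $A=\ball(x,\rho_1)\setminus\overline{\ball(x,\rho_2)}$ with $0<\rho_2<\rho_1$.
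\begin{enumerate}
\item[(a)] Let $s$ be complex valued, continuous and of class $\sobo^{1,2}$ near $\overline A$. Suppose that $s$ maps each boundary circle into an open disc. If $\psi\in\hold(\C)$ vanishes on these two discs, then $\int_A\psi(s)\det\nabla s=0$.
\item[(b)] If $\Gamma\in\sobo^{1,2}(A)\cap\hold(\overline A)$ vanishes on one boundary circle and is at least $L>0$ on the other, then $2\pi L^2\le\log(\rho_1/\rho_2)\int_A|\nabla\Gamma|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we may assume by mollification that $s$ is smooth. The integral then equals $\int_\C\psi(w)\deg(s,A,w)\dif w$. Outside the two discs, both boundary loops have winding number zero, so the degree vanishes there. Part (b) is the Cauchy--Schwarz inequality on radial segments.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

After multiplying stresses and displacements by suitable constants, we may assume
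\[
k=\sqrt2,\qquad\alpha+\beta=1 .
\]
We fix a disc $B$ of radius $r_*$ with $4B\Subset\Omega$. Constants $c,C>0$, and those implicit in $\lesssim$ and $O(\cdot)$, may depend on the data and on $B$. They never depend on the penalisation parameter $M$ or on the points and radii chosen below.

\subsection{Approximate Problems}
For $M\in\mathbb N$, let $\sigma_M$ be the minimiser in $\Sigma$ of
\[
\mathfrak D_M[S]\coloneqq\mathfrak D[S]+\frac M2\int_\Omega(|S^D|-k)_+^2,
\qquad\text{and let}\qquad P_M\coloneqq M(|\sigma_M^D|-k)_+\frac{\sigma_M^D}{|\sigma_M^D|}.
\]

\begin{lemma}\label{lem:approx}
We have $\sigma_M\to\sigma$ in $\lebe^2(\Omega;\rsym)$ and $\int_\Omega|P_M||\sigma_M^D|\lesssim1$. Moreover, $\sigma_M\in\sobo^{1,2}_{\locc}$, and there is $u_M\in(u_0+\V)\cap\sobo^{2,2}_{\locc}$ with
\begin{equation}\label{eq:law}
\ep(u_M)=\A\sigma_M+P_M .
\end{equation}
\end{lemma}

\begin{proof}
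Since $\mathfrak D_M[\sigma_M]\le\mathfrak D[\sigma]$, the sequence $(\sigma_M)$ is bounded in $\lebe^2$. Each weak cluster point is admissible in Definition~\ref{def:stress} and minimal, hence equal to $\sigma$. It also follows that $\mathfrak D[\sigma_M]\to\mathfrak D[\sigma]$, so the convergence is strong.

By minimality, $\A\sigma_M+P_M-\ep(u_0)$ is orthogonal to $\ep(\V)^\perp$. The space $\ep(\V)$ is closed in $\lebe^2$ by Korn's inequality, and \eqref{eq:law} follows. Testing with $\sigma_M-T_0$ and using \eqref{eq:safe}, we find
\[
\int_\Omega|P_M||\sigma_M^D|\lesssim\int_\Omega P_M\cdot(\sigma_M-T_0)=\int_\Omega(\ep(u_0)-\A\sigma_M)\cdot(\sigma_M-T_0)\lesssim1 .
\]
Finally, \eqref{eq:law} expresses $\sigma_M$ as a Lipschitz and strongly monotone function of $\ep(u_M)$, and $\di\sigma_M=\di T_0\in\lebe^2_{\locc}$. The local regularity thus follows from difference quotients and Korn's inequality.
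\end{proof}

We now suppress the index $M$ in all derived quantities. Let $(p,s)$ represent $\sigma_M$, and set
\[
\tau\coloneqq|s|,\qquad\ell\coloneqq M(\tau-1)_+,\qquad\varpi\coloneqq\ell s/\tau,\qquad\omega\coloneqq\im\partial u_M .
\]
Thus $\varpi$ represents $P_M$, and $\int_\Omega\ell\le\int_\Omega\ell\tau\lesssim1$. Let $b$ be a compactly supported Lipschitz function on $\C$ which equals $\frac12\di T_0$ in $4B$. Let $h\in\hold^{1,1/2}_{\locc}(\C;\C)$ be the Cauchy transform of $\alpha b$, so that $\db h=\alpha b$. We define real functions $q$ and $v$ by
\[
q+iv\coloneqq p+i\omega-h .
\]
Note that $\nabla q=\nabla p+O(1)$ in $4B$. Equation \eqref{eq:law} reads
\[
\partial u_M=\beta p+i\omega,\qquad \db u_M=\alpha s+\varpi .
\]
The equilibrium equation and the identity $\partial\db u_M=\db\partial u_M$ therefore give
\begin{equation}\label{eq:system}
\db p+\partial s=b,\qquad\partial\varpi=\db(p+i\omega)-\alpha b=\db(q+iv)\qquad\text{in }4B .
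\end{equation}

\subsection{A Priori Estimates}
The natural second order energy density is
\[
\En\coloneqq|\nabla p|^2+|\nabla s|^2+\nabla s\cdot\nabla\varpi .
\]
Almost everywhere on $\{\tau\le1\}$ we have $\nabla\varpi=0$ and $\nabla\ell=0$. On $\{\tau>1\}$, with $\nabla\vt\coloneqq\im(\nabla s/s)$, we have
\begin{equation}\label{eq:density}
|\nabla s|^2=|\nabla\tau|^2+\tau^2|\nabla\vt|^2,\qquad\nabla s\cdot\nabla\varpi=M|\nabla\tau|^2+\ell\tau|\nabla\vt|^2 .
\end{equation}
Since $\ell/\tau\le M$, and since $|\nabla p|\lesssim|\nabla s|+1$ by \eqref{eq:system}, it follows that
\begin{equation}\label{eq:basic}
\ell|\nabla\sigma_M|\lesssim(\ell\tau\En)^{1/2}+\ell,\qquad|\nabla\varpi|+|\nabla\omega|\lesssim(M\En)^{1/2}+1 .
\end{equation}
Next, $4\,\db p\cdot\db(p+i\omega)=|\nabla p|^2-J(p,\omega)$. Hence \eqref{eq:polar} and \eqref{eq:system} give
\begin{align}
|\nabla p|^2+\nabla s\cdot\nabla\varpi&=J(p,\omega)-[s,\varpi]+4b\cdot(\partial\varpi+\alpha\db p),\notag\\
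|\nabla s|^2&\le2|\nabla p|^2-[s,s]+C.\label{eq:grads}
\end{align}
With Young's inequality, these combine to
\begin{equation}\label{eq:jacobian}
\En\le4J(p,\omega)-4[s,\varpi]-[s,s]+16\,b\cdot\partial\varpi+C\qquad\text{in }4B .
\end{equation}
This implies the classical uniform estimate (cp.~\cite{FS,BeFr,Loe}), which we prove in Section~\ref{sec:app}.

\begin{lemma}\label{lem:energy}
We have $\int_{3B}\En\lesssim1$.
\end{lemma}

Although hole-filling degenerates as $M\to\infty$, it is strong enough to show that the violation of the yield condition tends to zero uniformly.

\begin{lemma}\label{lem:uniform}
Each $\sigma_M$ is continuous in $2B$, and $\tau\le1+CM^{-1/4}$ there.
\end{lemma}

\begin{proof}
Let $x\in2B$, $r\le r_*/2$ and $A=\ball(x,2r)\setminus\ball(x,r)$. We multiply \eqref{eq:jacobian} by a standard cut-off function between the two discs. In the Jacobians we subtract from $\omega$, $\varpi$ and $s$ their mean values on $A$ and apply \eqref{eq:parts}. Poincar\'e's inequality on $A$, \eqref{eq:basic} and Lemma~\ref{lem:energy} give
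\begin{align*}
\int_{\ball(x,r)}\En&\lesssim\|\nabla\sigma_M\|_{\lebe^2(A)}\big\||\nabla\omega|+|\nabla\varpi|+|\nabla s|\big\|_{\lebe^2(A)}+\int_{\ball(x,2r)}(|\nabla\varpi|+1)\\
&\lesssim\sqrt M\Big(\int_A\En+r\Big).
\end{align*}
Thus $G(r)\coloneqq r+\int_{\ball(x,r)}\En$ satisfies $G(r)\le C\sqrt M\,(G(2r)-G(r))$. By iteration, there is $\theta\in(0,1)$ with $\log(1/\theta)\lesssim\sqrt M$ such that $G(\theta^jr_*)\lesssim2^{-j}$ for all $j\ge0$. Continuity follows from Morrey's lemma.

For $y\coloneqq(\tau-1)_+$ we have $\int_\Omega y\lesssim M^{-1}$ and $M|\nabla y|^2\le\En$. We apply the Cauchy--Schwarz inequality on the annuli with radii $\theta^{j+1}r_*$ and $\theta^jr_*$, and obtain
\[
y(x)\lesssim\frac1M+\int_{\ball(x,r_*)}\frac{|\nabla y(z)|}{|z-x|}\dif z\lesssim\frac1M+\sum_{j\ge0}\Big(\frac{2^{-j}}{M}\log\frac1\theta\Big)^{1/2}\lesssim M^{-1/4}.\qedhere
\]
\end{proof}

From now on $M$ is so large that $\tau\le2$ in $2B$. The following Morrey estimate (cp.~\cite{HK,BuFr}) serves only to control the body force. It is also proved in Section~\ref{sec:app}.

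\begin{lemma}\label{lem:morrey}
There is $\gamma\in(0,1]$, independent of $M$, such that $\int_{\ball(x,r)}\ell\lesssim r^\gamma$ for all $x\in B$ and $r\le r_*/2$.
\end{lemma}

All negligible terms will be bounded by the function $\Rem$, where
\[
\kappa\coloneqq M^{-1/8},\qquad m\coloneqq1+\ell,\qquad\Rem\coloneqq\kappa\En+(m\En)^{1/2}+m .
\]
By \eqref{eq:basic} and the three preceding lemmas,
\begin{equation}\label{eq:rem}
m(1+|\nabla\sigma_M|)\lesssim\Rem\ \text{ in }2B,\qquad\int_{\ball(x,r)}\Rem\lesssim\kappa+r^{\gamma/2}\ \text{ for }x\in B,\ r\le r_*/2 .
\end{equation}

\subsection{Pointwise Inequalities}
In this subsection we work in $2B$. By \eqref{eq:system}, the functions $q$ and $v$ satisfy the Cauchy--Riemann equations a.e.~on $\{\tau\le1\}$. Hence, for every real Sobolev function $a$,
\begin{equation}\label{eq:CR}
J(a,v)=\nabla a\cdot\nabla q\quad\text{and}\quad|\nabla v|=|\nabla q|\qquad\text{a.e.~on }\{\tau\le1\}.
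\end{equation}
On the open set $\{\tau<1\}$ the function $q+iv$ is holomorphic. There $p\in\hold^{1,1/2}_{\locc}$, and the first equation in \eqref{eq:system} shows that $\sigma_M$ is of class $\hold^1$.

On the open set $\{\tau>0\}$ we write locally $s=\tau\exp(i\vt)$, with a continuous function $\vt$ of class $\sobo^{1,2}$. Let $e\coloneqq\exp(i\vt/2+i\pi/4)$. We denote by $D_1$ and $D_2$ the derivatives in the slip directions $e$ and $ie$, and we define real functions $b_1,b_2$ by $b_1+ib_2\coloneqq2\bar eb$. Then
\[
2\bar e\db=D_1+iD_2,\qquad 2e\partial=D_1-iD_2,\qquad\bar e\exp(i\vt)=-ie .
\]
Consequently $2\bar e\,\partial s=\tau D_1\vt-D_2\tau-i(\tau D_2\vt+D_1\tau)$, and the same formula holds for $\varpi$ with $\ell$ in place of $\tau$. The system \eqref{eq:system} becomes
\begin{align}
D_1p&=-\tau D_1\vt+D_2\tau+b_1,& D_2p&=\tau D_2\vt+D_1\tau+b_2,\label{eq:hencky}\\
D_2(v-\ell)&=D_1q-\ell D_1\vt,& D_1(v+\ell)&=-D_2q-\ell D_2\vt.\label{eq:geiringer}
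\end{align}

We fix a smooth function of $\tau$ with values in $[0,1]$ which vanishes for $\tau\le\frac13$ and equals $1$ for $\tau\ge\frac12$, and we denote it by $\chi$. We set
\[
\xi_\pm\coloneqq p\pm\vt,\qquad U_\pm\coloneqq v\pm\ell,\qquad X_+\coloneqq\chi b_1ie,\qquad X_-\coloneqq-\chi b_2e .
\]
The vector fields $X_\pm$ do not change when $e$ is replaced by $-e$. They are thus Lipschitz functions of $(x,s)$, they are defined in all of $2B$, and
\begin{equation}\label{eq:X}
|X_\pm|\lesssim1,\qquad|\nabla X_\pm|\lesssim1+|\nabla\sigma_M| .
\end{equation}

\begin{lemma}\label{lem:plastic}
Almost everywhere on $\{\tau>1\}$,
\[
J(\xi_\pm,U_\pm)-X_\pm\cdot\nabla U_\pm\ge\tfrac12|\nabla\xi_\pm|^2-C\Rem\qquad\text{and}\qquad|X_\pm\cdot\nabla U_\mp|\lesssim\Rem .
\]
\end{lemma}

\begin{proof}
Let $a_1\coloneqq D_2\tau-(\tau-1)D_1\vt$ and $a_2\coloneqq D_1\tau+(\tau-1)D_2\vt$. Then \eqref{eq:hencky} reads
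\begin{equation}\label{eq:transport}
D_1\xi_+=a_1+b_1,\qquad D_2\xi_-=a_2+b_2 .
\end{equation}
By Lemma~\ref{lem:uniform}, both $\tau-1$ and $m/M$ are $O(\kappa^2)$. So \eqref{eq:density}, \eqref{eq:hencky} and \eqref{eq:geiringer} yield
\begin{equation}\label{eq:sizes}
\begin{gathered}
|\nabla\vt|\le(\En/m)^{1/2},\qquad|\nabla\tau|+|a_1|+|a_2|\lesssim\kappa(\En/m)^{1/2},\\
|\nabla\xi_\pm|\lesssim(\En/m)^{1/2}+1,\qquad|D_2U_-|+|D_1U_+|\lesssim(m\En)^{1/2}+1 .
\end{gathered}
\end{equation}
The last bound is the second assertion.

Since $U_+-U_-=2\ell$ and $\nabla\ell=M\nabla\tau$, we get from \eqref{eq:transport}
\begin{align*}
D_1\xi_+D_2U_+-X_+\cdot\nabla U_+&=a_1D_2U_-+2M(D_2\tau)^2-2\ell D_1\vt D_2\tau\ge-C\Rem,\\
-D_2\xi_-D_1U_--X_-\cdot\nabla U_-&=-a_2D_1U_++2M(D_1\tau)^2+2\ell D_2\vt D_1\tau\ge-C\Rem .
\end{align*}
To treat the other half of each Jacobian, we insert $2p=\xi_++\xi_-$ and $2\vt=\xi_+-\xi_-$ into \eqref{eq:geiringer}. With \eqref{eq:transport} this gives
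\[
-D_1U_+=\tfrac m2D_2\xi_++O(m|a_2|+m),\qquad D_2U_-=\tfrac m2D_1\xi_-+O(m|a_1|+m).
\]
By \eqref{eq:sizes} it follows that
\[
-D_2\xi_+D_1U_+\ge\tfrac12(D_2\xi_+)^2-C\Rem,\qquad D_1\xi_-D_2U_-\ge\tfrac12(D_1\xi_-)^2-C\Rem .
\]
We add the respective inequalities and note that $(D_1\xi_+)^2+(D_2\xi_-)^2\lesssim\Rem$ by \eqref{eq:transport}.
\end{proof}

To continue each of the two inequalities separately into the elastic zone, we measure the distance to the yield surface by
\[
W\coloneqq\min\{(-\log\tau)_+,\log4\}.
\]

\begin{lemma}\label{lem:both}
Almost everywhere on $\{\tau>\frac14\}$,
\[
J(\xi_\pm,U_\pm\mp W)\pm J(p,W)\mp2X_\pm\cdot\nabla\ell\ge\tfrac14\big(|\nabla\xi_\pm|^2+|\nabla W|^2\big)-CW|\nabla p|^2-C\Rem .
\]
\end{lemma}

\begin{proof}
On $\{\tau>1\}$ we have $W=0$, and the claim follows from Lemma~\ref{lem:plastic} because $U_\pm=U_\mp\pm2\ell$.

Almost everywhere on $\{\frac14<\tau\le1\}$ we have $\nabla\ell=0$, $\nabla W=-\nabla\tau/\tau$ and $1/\tau=1+O(W)$. Up to errors $O(W|\nabla p|+1)$, the equations \eqref{eq:hencky} therefore say that
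\[
(D_1\xi_+,D_2\xi_+)=(-D_2W,\,2D_2p+D_1W),\qquad(D_1\xi_-,D_2\xi_-)=(2D_1p+D_2W,\,-D_1W).
\]
We use \eqref{eq:CR} and $\nabla q=\nabla p+O(1)$. Up to errors $O\big((W|\nabla p|+1)(|\nabla p|+|\nabla W|+1)\big)$, we find
\begin{align*}
J(\xi_+,v-W)+J(p,W)&=2(D_2p)^2+2D_2p\,D_1W+|\nabla W|^2=\tfrac12\big(|\nabla\xi_+|^2+|\nabla W|^2\big),\\
J(\xi_-,v+W)-J(p,W)&=2(D_1p)^2+2D_1p\,D_2W+|\nabla W|^2=\tfrac12\big(|\nabla\xi_-|^2+|\nabla W|^2\big).
\end{align*}
As $W$ is bounded, the errors are at most $\frac14|\nabla W|^2+CW|\nabla p|^2+C\Rem$.
\end{proof}

\subsection{A Hardy-type Inequality on the Elastic Zone}
We fix $x\in B$ and $0<R\le\min\{r_*/2,1/3\}$, and we suppose that $M$ is so large that $\kappa\le R$. We write
\[
N\coloneqq\log\frac1R,\qquad\nu\coloneqq R^{\gamma/2},\qquad\mathcal G\coloneqq\ball(x,R^2)\cap\{\tau<1\}
\]
and
\begin{equation}\label{eq:delta}
\delta=\delta_M(x,R)\coloneqq R+\frac1N\int_{\ball(x,R)\setminus\ball(x,R^2)}\frac{|\nabla\sigma_M(z)|}{|z-x|}\dif z .
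\end{equation}
Lemma~\ref{lem:energy} and \eqref{eq:rem} show that $\delta\lesssim N^{-1/2}$ and $\int_{\ball(x,R)}\Rem\lesssim\nu$.

\begin{lemma}\label{lem:level}
There is a constant $C_0$ such that, for every Borel set $I\subset\R$,
\[
\int_{\mathcal G\cap\{v\in I\}}|\nabla v|^2\le C_0\big(\delta\mathscr L^1(I)+\nu\big).
\]
\end{lemma}

\begin{proof}
Let $\psi\in\hold_c(\R;[0,1])$, $\Psi(t)\coloneqq\int_{-\infty}^t\psi$ and $\Psi_\pm\coloneqq\Psi(U_\pm)$. The difference $\Psi_+-\Psi_-$ vanishes on $\{\tau\le1\}$. Hence
\[
Q\coloneqq J(p,\Psi_++\Psi_-)+J(\vt,\Psi_+-\Psi_-)-X_+\cdot\nabla\Psi_+-X_-\cdot\nabla\Psi_-
\]
is well defined in $2B$, with the second term read as zero on $\{\tau\le1\}$. On $\{\tau>1\}$, Lemma~\ref{lem:plastic} gives
\[
Q=\sum_\pm\psi(U_\pm)\big(J(\xi_\pm,U_\pm)-X_\pm\cdot\nabla U_\pm\big)\ge-C\Rem .
\]
Almost everywhere on $\{\tau\le1\}$, \eqref{eq:CR} gives
\[
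Q=\psi(v)\big(2\nabla p\cdot\nabla q-(X_++X_-)\cdot\nabla v\big)\ge2\psi(v)|\nabla v|^2-C\Rem .
\]

Let $\eta(z)\coloneqq\min\{1,N^{-1}(\log(R/|z-x|))_+\}$. It equals $1$ on $\ball(x,R^2)$ and vanishes outside $\ball(x,R)$. In $\int\eta Q$ we move all derivatives off $\Psi_\pm$. This is legitimate for the second term as well, even if $\vt$ is multivalued: $\nabla\vt$ is a curl-free $\lebe^2$-field on the open set $2B\cap\{\tau>\frac12\}$, and $\eta(\Psi_+-\Psi_-)$ has compact support in this set. With \eqref{eq:X} we obtain
\[
\int\eta Q\lesssim\|\Psi\|_{\lebe^\infty}\int(|\nabla\eta|+\eta)(|\nabla\sigma_M|+1)\lesssim\delta\int_\R\psi\dif t .
\]
Altogether, $\int_{\mathcal G}\psi(v)|\nabla v|^2\lesssim\delta\int_\R\psi\dif t+\nu$. The claim follows for open sets $I$ by monotone convergence, and for Borel sets by outer regularity of $\mathscr L^1$.
\end{proof}

\begin{lemma}\label{lem:hardy}
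Let $\varphi\in\sobo^{1,2}(\R^2)\cap\hold(\R^2)$ be locally Lipschitz in $\mathcal G$, vanish outside $\mathcal G$, and satisfy $|\varphi|\le2$. Then
\[
\int\varphi^2|\nabla p|^2\lesssim\delta^2\int|\nabla\varphi|^2+\nu .
\]
\end{lemma}

\begin{proof}
Since $|\nabla p|\le|\nabla v|+C$ in $\mathcal G$, it suffices to estimate $\int_{\mathcal G'}\varphi^2|\nabla v|^2$, where $\mathcal G'$ is the union of those components of $\mathcal G$ on which the holomorphic function $q+iv$ is not constant. Put
\[
\Lambda_t\coloneqq\mathcal G'\cap\{v=t\},\qquad\mathfrak j(t)\coloneqq\int_{\Lambda_t}|\nabla v|\dif\mathcal H^1,\qquad I\coloneqq\{t\colon\mathfrak j(t)>2C_0\delta\}.
\]
By the coarea formula, $\mathfrak j$ is integrable, and Lemma~\ref{lem:level} gives $\int_I\mathfrak j\dif t\le\frac12\int_I\mathfrak j\dif t+C_0\nu$. Hence the set $\{v\in I\}$ contributes at most $8C_0\nu$ to our integral.

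For all but countably many $t$, the set $\Lambda_t$ contains no critical point of $v$. It is then a one-dimensional manifold which is relatively closed in $\mathcal G'$. By the Cauchy--Riemann equations, $q$ is strictly monotone along each of its components, so no component is compact. Every component therefore accumulates at $\partial\mathcal G'$, where $\varphi$ vanishes. Consequently $\sup_{\Lambda_t}|\varphi|\le\int_{\Lambda_t}|\nabla\varphi|\dif\mathcal H^1$ for a.e.~$t$, and
\[
\int_{\Lambda_t}\varphi^2|\nabla v|\dif\mathcal H^1\le\mathfrak j(t)\Big(\int_{\Lambda_t}|\nabla\varphi|\dif\mathcal H^1\Big)^2\le\mathfrak j(t)^2\int_{\Lambda_t}\frac{|\nabla\varphi|^2}{|\nabla v|}\dif\mathcal H^1 .
\]
We integrate over $t\notin I$ and use the coarea formula once more.
\end{proof}

\subsection{Comparison of the Stress on Two Circles}
The energy $E$ of an annulus with logarithmic width of order $N$ bounds the change of $\sigma_M$ across it only by $(NE)^{1/2}$. The next proposition gains the factor $\delta$.

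\begin{proposition}\label{prop:annulus}
There is $R_*>0$, depending only on the data and on $B$, with the following property. Let $x\in B$, $R\le R_*$, $\kappa\le R$ and $R^8\le\rho_2<\rho_1\le R^2$. Suppose that the oscillation of $\sigma_M$ on each of the circles $\partial\ball(x,\rho_i)$ is at most $N^{-1/4}$. Let $A$ be the open annulus between them, and let $E\coloneqq\int_A\En$. Then, for all $z_i\in\partial\ball(x,\rho_i)$,
\[
\min\{1,|\sigma_M(z_1)-\sigma_M(z_2)|\}\lesssim N^{-1/10}+N^{1/2}\delta_M(x,R)E^{1/2}.
\]
\end{proposition}

\begin{proof}
We write $p_i\coloneqq p(z_i)$, $s_i\coloneqq s(z_i)$ and
\[
\lambda\coloneqq N^{-1/10},\qquad K\coloneqq\delta^2E+N^{-6/5},\qquad L_0\coloneqq(NK)^{1/2}.
\]
It suffices to bound the left-hand side by $CL_0$. We have $E\lesssim1$ and $\delta\lesssim N^{-1/2}$, and $\nu$ is exponentially small in $N$. Therefore
\begin{equation}\label{eq:numerology}
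K\lesssim N^{-1},\qquad\delta^2\lambda^{-4}\lesssim N^{-3/5},\qquad\lambda^{-2}\nu^{1/2}\lesssim K .
\end{equation}
We take $R_*$ so small that $\lambda\le\frac1{40}$ and that the quantities of size $O(N^{-1/4})$ below are less than $\lambda$.

We shall estimate several numbers $L\le1$ by $CL_0$. As $\lambda\le L_0$, we may always assume $L>8\lambda$. Given such an $L$, let $\zeta_L\colon\R\to[0,1]$ vanish outside $[\lambda,L-\lambda]$, equal $1$ on $[2\lambda,L-2\lambda]$, and be affine on the two remaining intervals. Let $\Gamma_L(t)\coloneqq\int_0^t\zeta_L^2$. Then $0\le\Gamma_L\le1$, $\Gamma_L=0$ on $[0,\lambda]$, and $\Gamma_L\ge L/2$ on $[L-\lambda,\infty)$. By Lemma~\ref{lem:annuli}(b), the bound $L\lesssim L_0$ follows once we have a function $\Gamma\in\sobo^{1,2}(A)\cap\hold(\overline A)$ with
\begin{equation}\label{eq:goal}
\Gamma=0\text{ on one circle},\qquad\Gamma\ge L/2\text{ on the other},\qquad\int_A|\nabla\Gamma|^2\lesssim K .
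\end{equation}
All test functions for Lemma~\ref{lem:hardy} below vanish near $\partial A$ and are extended by zero outside $A$. They are locally Lipschitz in $\mathcal G$ because $\sigma_M$ is of class $\hold^1$ there.

\medskip
\emph{Step 1: The energy at elastic values.} Let $\zeta\colon\C\to[0,1]$ be a Lipschitz function with $\zeta(w)=0$ whenever $|w|\ge1$, $|w-s_1|\le\lambda$ or $|w-s_2|\le\lambda$. For $j\in\{0,1,2\}$ put $H_j\coloneqq\int_A\zeta(s)^{2j}|\nabla\sigma_M|^2$, so that $H_0\lesssim E$. We multiply \eqref{eq:grads} by $\zeta(s)^{2j}$ and use Lemma~\ref{lem:annuli}(a). Then we apply Lemma~\ref{lem:hardy} to $\varphi=\zeta(s)^j$. For $j\in\{1,2\}$ this gives
\[
H_j\lesssim\int_A\zeta(s)^{2j}|\nabla p|^2+\nu\lesssim\delta^2\operatorname{Lip}(\zeta)^2H_{j-1}+\nu .
\]
In view of \eqref{eq:numerology}, we conclude that
\begin{align}
\int_A\zeta(s)^2|\nabla\sigma_M|^2&\lesssim K\qquad\text{if }\operatorname{Lip}(\zeta)\lesssim1,\label{eq:el1}\\
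\int_A\zeta(s)^4|\nabla\sigma_M|^2&\lesssim K\qquad\text{if }\operatorname{Lip}(\zeta)\le\lambda^{-1}.\label{eq:el2}
\end{align}

\emph{Step 2: Reduction to two cases.} Let $L\coloneqq\min\{1-|s_1|,|s_1-s_2|\}$. If $L>8\lambda$, then \eqref{eq:el2} applies to $\zeta(w)=\zeta_L(|w-s_1|)$, and so $\Gamma=\Gamma_L(|s-s_1|)$ satisfies \eqref{eq:goal}. The two circles may be interchanged in this argument. Hence
\begin{equation}\label{eq:deviator}
\min\{1-|s_i|,|s_1-s_2|\}\le CL_0\qquad\text{for }i=1,2 .
\end{equation}
Since $|s_i|\le1+C\kappa^2$ and $\kappa\le R$, it follows that
\begin{equation}\label{eq:radial}
\big||s_1|-|s_2|\big|\lesssim L_0 .
\end{equation}
If the left-hand side of \eqref{eq:radial} is at least $\frac18$, then $1\lesssim L_0$ and we are done. Otherwise, either both $|s_i|$ are at most $\frac78$, or both are at least $\frac34$.

\medskip
\emph{Step 3: The case $|s_1|,|s_2|\le\frac78$.} Here \eqref{eq:deviator} gives $|s_1-s_2|\lesssim L_0$. It remains to estimate $L\coloneqq\min\{1,|p_1-p_2|\}$. Let $\psi\colon\C\to[0,1]$ be a fixed smooth function which equals $1$ for $|w|\le\frac{15}{16}$ and $0$ for $|w|\ge\frac{31}{32}$. We apply \eqref{eq:el1} to a function $\zeta$ which equals $1$ on the support of $\nabla\psi$ and is supported in $\{\frac9{10}\le|w|\le1\}$. This gives $\int_A|\nabla(\psi(s))|^2\lesssim K$.

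Now put $H_j\coloneqq\int_A\psi(s)^2\zeta_L(|p-p_1|)^{2j}|\nabla p|^2$. Lemma~\ref{lem:hardy} with $\varphi=\psi(s)\zeta_L(|p-p_1|)^j$ yields
\[
H_j\lesssim K+\delta^2\lambda^{-2}H_{j-1}\qquad\text{for }j\in\{1,2\}.
\]
Thus $H_2\lesssim K$, and $\Gamma=\psi(s)\Gamma_L(|p-p_1|)$ satisfies \eqref{eq:goal}.

\medskip
\emph{Step 4: The case $|s_1|,|s_2|\ge\frac34$; a single-valued angle.} By \eqref{eq:el1},
\begin{equation}\label{eq:deep}
\int_{A\cap\{\tau\le1/2\}}(|\nabla\sigma_M|^2+1)\lesssim K\lesssim N^{-1}.
\end{equation}
As $s$ is of class $\hold^1$ on $\{\tau<1\}$, the area formula shows that $s(A\cap\{\tau<\frac12\})$ has measure $O(N^{-1})$. If $R_*$ is small, there is therefore a point $w_0\notin s(\overline A)$ with $|w_0|<\frac14$. The loop described by $s-w_0$ on a boundary circle has winding number zero, so $s-w_0$ has a continuous argument on $\overline A$. On
\[
A'\coloneqq\overline A\cap\{\tau>\tfrac14\}
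\]
the quotient $s/(s-w_0)$ has positive real part. Hence $s$ has a continuous argument $\vt$ on $A'$. We fix this branch. Then $\xi_\pm$ are single-valued on $A'$, and their oscillation on each boundary circle is $O(N^{-1/4})$.

\medskip
\emph{Step 5: The case $|s_1|,|s_2|\ge\frac34$; the invariants.} We fix a sign and write $\xi\coloneqq\xi_\pm$, $X\coloneqq X_\pm$ and $Y\coloneqq U_\pm\mp W$. By \eqref{eq:radial}, the proof is complete once we have estimated
\[
L\coloneqq\min\{1,|\xi(z_1)-\xi(z_2)|\}
\]
for both signs. Let $\zeta\coloneqq\zeta_L(|\xi-\xi(z_1)|)$ on $A'$. This function vanishes near $\partial A$. Products containing the factor $\chi$ are extended by zero to $A\setminus A'$. With $\widehat W\coloneqq\chi W$ we define, for $0\le j\le4$,
\[
H_j\coloneqq\int_{A'}\zeta^{2j}\big(|\nabla\xi|^2+|\nabla W|^2\big),\qquad\Pi_j\coloneqq\int_A\zeta^{2j}\widehat W^2|\nabla p|^2 .
\]
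Both sequences are non-increasing, and $H_0\lesssim1$. The function $\widehat W$ vanishes on $\{\tau\ge1\}$ and satisfies $|\nabla\widehat W|\lesssim|\nabla W|$. So Lemma~\ref{lem:hardy} with $\varphi=\zeta^j\widehat W$ gives
\begin{equation}\label{eq:Pi}
\Pi_j\lesssim\delta^2\lambda^{-2}H_{j-1}+\nu\qquad\text{for }j\ge1 .
\end{equation}

Let $j\in\{2,4\}$. We multiply the inequality of Lemma~\ref{lem:both} by $\chi\zeta^{2j}$ and integrate over $A$. Using \eqref{eq:deep} on the set where $\chi\ne1$, we obtain
\begin{align*}
H_j&\lesssim K+\Big|\int_A\chi\zeta^{2j}J(\xi,Y)\Big|+\Big|\int_A\chi\zeta^{2j}J(p,W)\Big|+\Big|\int_A\chi\zeta^{2j}X\cdot\nabla\ell\Big|+\int_A\zeta^{2j}\widehat W|\nabla p|^2\\
&\eqqcolon K+\mathbf I+\mathbf{II}+\mathbf{III}+\mathbf{IV}.
\end{align*}

For the first term, let $\Theta(t)\coloneqq\int_0^{t-\xi(z_1)}\zeta_L(|t'|)^{2j}\dif t'$, so that $|\Theta|\le1$. The function $\chi\Theta(\xi)$ is constant near each boundary circle, and hence $\int_AJ(\chi\Theta(\xi),Y)=0$. The gradient of $\chi$ vanishes outside $\{\tau\le\frac12\}$, and on this set $|\nabla Y|\lesssim|\nabla\sigma_M|+1$ by \eqref{eq:CR}. Thus \eqref{eq:deep} gives
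\[
\mathbf I=\Big|\int_{A'}\Theta(\xi)J(\chi,Y)\Big|\lesssim K .
\]

For the second term we use $\int_AJ(p,\chi\zeta^{2j}W)=0$ and again \eqref{eq:deep}:
\[
\mathbf{II}\lesssim K+\lambda^{-1}\int_{A'}\zeta^{2j-1}\widehat W|\nabla p||\nabla\xi|\le K+\lambda^{-1}\Pi_{j-1}^{1/2}H_j^{1/2}.
\]

In the third term we integrate by parts. By \eqref{eq:X}, \eqref{eq:rem} and \eqref{eq:numerology},
\[
\mathbf{III}\lesssim\lambda^{-1}\int_A\ell\,(1+|\nabla\sigma_M|)\lesssim\lambda^{-1}\nu\lesssim K .
\]

For the last term we split $\widehat W\le\min\{\widehat W,\lambda\}+\lambda^{-1}\widehat W^2$ and set $\varphi\coloneqq\zeta^{2j}\min\{\widehat W,\lambda\}$. The truncation at height $\lambda$ compensates for the slope of $\zeta_L$, so that $|\nabla\varphi|\lesssim\zeta^{2j-1}(|\nabla\xi|+|\nabla W|)$ on $A'$. As $2j-1\ge j$, we get $\int|\nabla\varphi|^2\lesssim H_j$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:hardy} now give
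\[
\mathbf{IV}\le E^{1/2}\Big(\int_A\varphi^2|\nabla p|^2\Big)^{1/2}+\lambda^{-1}\Pi_j\lesssim K^{1/2}H_j^{1/2}+K+\lambda^{-1}\Pi_j .
\]

We collect the four estimates and absorb $H_j$ by Young's inequality. With \eqref{eq:Pi} and \eqref{eq:numerology} we arrive at
\[
H_j\lesssim K+\lambda^{-2}\Pi_{j-1}\lesssim K+N^{-3/5}H_{j-2}\qquad\text{for }j\in\{2,4\}.
\]
Hence $H_4\lesssim K+N^{-6/5}\lesssim K$. Together with \eqref{eq:deep}, this shows that $\Gamma=\chi\,\Gamma_L(|\xi-\xi(z_1)|)$ satisfies \eqref{eq:goal}.
\end{proof}

\subsection{Continuity of the Stress}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:approx} and~\ref{lem:energy}, $\sigma_M\rightharpoonup\sigma$ weakly in $\sobo^{1,2}(3B;\rsym)$. We pass to a subsequence along which $|\nabla\sigma_M|\rightharpoonup g$ weakly in $\lebe^2(3B)$.

Let $(S)_{x,\rho}$ denote the mean value of a field $S$ on $\partial\ball(x,\rho)$. We have $(\sigma)_{x,\rho}\to\sigma(x)$ as $\rho\searrow0$ at every Lebesgue point $x\in B$ with $\int_{2B}|\nabla\sigma(z)||z-x|^{-1}\dif z<\infty$, and hence almost everywhere in $B$. Let $x\ne y$ be two such points, and suppose that $d\coloneqq|x-y|$ is small. For $j\ge0$ we set
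\[
R_0\coloneqq d^{1/4},\qquad R_{j+1}\coloneqq R_j^2,\qquad N_j\coloneqq\log(1/R_j)=2^jN_0 .
\]

Fix $n\in\mathbb N$, and let $M$ be so large that $\kappa\le R_n$. The interval $(R_{j+1},R_j)$ has length $N_j$ with respect to $\mathrm d\rho/\rho$. By Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality, it therefore contains a radius $\rho_j$, depending on $M$, such that the oscillation of $\sigma_M$ is $O(N_j^{-1/2})$ on both $\partial\ball(x,\rho_j)$ and $\partial\ball(y,\rho_j)$.

For $1\le j\le n$ we have $R_{j-1}^8\le\rho_{j+1}<\rho_j\le R_{j-1}^2$. If $d$ is small enough, Proposition~\ref{prop:annulus} applies to these two radii with $R=R_{j-1}$, at either centre. For a fixed centre the annuli are disjoint, so the sum of their energies is bounded. Moreover, $\rho_1>R_2=d$, so the circles of radius $\rho_1$ about $x$ and $y$ intersect. Starting from a common point of these circles, we add the estimates along both chains of annuli. The Cauchy--Schwarz inequality for sums gives
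\[
\min\big\{1,|(\sigma_M)_{x,\rho_{n+1}}-(\sigma_M)_{y,\rho_{n+1}}|\big\}\lesssim N_0^{-1/10}+\sum_{x'\in\{x,y\}}\Big(\sum_{j=0}^{n-1}N_j\,\delta_M(x',R_j)^2\Big)^{1/2},
\]
with a constant independent of $n$.

Now let $M\to\infty$. By \eqref{eq:delta} and the definition of $g$,
\[
\lim_{M\to\infty}N_j\,\delta_M(x',R_j)^2\lesssim N_jR_j^2+\int_{\ball(x',R_j)\setminus\ball(x',R_{j+1})}g^2 .
\]
The functions $\rho\mapsto(\sigma_M)_{x',\rho}$ converge weakly in $\sobo^{1,2}$, and hence uniformly, on $[R_{n+2},R_{n+1}]$. So there is a radius $\rho$ in this interval with
\[
\min\{1,|(\sigma)_{x,\rho}-(\sigma)_{y,\rho}|\}\lesssim N_0^{-1/10}+\|g\|_{\lebe^2(\ball(x,2R_0))}.
\]
Letting $n\to\infty$, we obtain the same bound for $\min\{1,|\sigma(x)-\sigma(y)|\}$.

Since $g^2$ is integrable, the right-hand side tends to zero with $d$, uniformly in $x\in B$. For small $d$ the minimum can therefore be dropped, and \eqref{eq:modulus} holds on a subset of $B$ of full measure. Consequently $\sigma$ has a uniformly continuous representative on $B$, and this representative satisfies \eqref{eq:modulus}. The discs $B$ with $4B\Subset\Omega$ cover $\Omega$, which finishes the proof.
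\end{proof}

\section{Generalised Minimisers and the Flow Rule}\label{sec:flow}

We now return to the primal problem \eqref{eq:primal}. The integrand is an infimal convolution,
\begin{equation}\label{eq:infconv}
F(Z)=\min\big\{\tfrac12\A S\cdot S+k|Q|\colon Z=\A S+Q,\ \tr Q=0\big\},
\end{equation}
and the minimum is attained at $S=\mathrm DF(Z)$.

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
For $w\in u_0+\V$, let $\ep(w)=\A S+Q$ be the optimal splitting in \eqref{eq:infconv}. Since $\sigma\in\Sigma$, the integral $\int_\Omega(\sigma-T_0)\cdot\ep(w)$ does not depend on $w$. Hence there is a constant $c_0$ with
\begin{equation}\label{eq:gap}
\mathfrak F[w]-c_0=\int_\Omega\tfrac12\A(S-\sigma)\cdot(S-\sigma)+\int_\Omega\big(k|Q|-\sigma^D\cdot Q\big),
\end{equation}
and both integrands are non-negative.

For $w=u_M$ we may use the splitting \eqref{eq:law} instead, and then \eqref{eq:gap} holds with ``$\le$''. We have $k|P_M|\le\sigma_M\cdot P_M$, and Lemma~\ref{lem:approx} gives
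\[
\int_\Omega(\sigma_M-\sigma)\cdot P_M=\int_\Omega(\sigma_M-\sigma)\cdot(\ep(u_0)-\A\sigma_M)\to0 .
\]
Thus $c_0$ is the infimum in \eqref{eq:primal}.

Let $(w_j)$ be a minimising sequence such that $\ep(w_j)$ converges weakly-$*$ to $\mathrm Eu$, and let $\ep(w_j)=\A S_j+Q_j$ be the optimal splittings. By \eqref{eq:gap}, $S_j\to\sigma$ in $\lebe^2$ and $k|Q_j|-\sigma^D\cdot Q_j\to0$ in $\lebe^1$. In particular, $Q_j$ converges weakly-$*$ to $P$. Let $\psi\in\hold_c(\Omega)$ be non-negative. By Theorem~\ref{thm:main}, $\psi\sigma^D$ is an admissible test function for this convergence, and so
\[
k\int_\Omega\psi\dif|P|\le\liminf_{j\to\infty}k\int_\Omega\psi|Q_j|=\lim_{j\to\infty}\int_\Omega\psi\,\sigma^D\cdot Q_j=\int_\Omega\psi\,\sigma^D\cdot\mathrm dP .
\]
Therefore $\sigma^D\cdot\frac{\mathrm dP}{\mathrm d|P|}\ge k$ holds $|P|$-a.e. By continuity, $|\sigma^D|\le k$ everywhere in $\Omega$. This forces $\frac{\mathrm dP}{\mathrm d|P|}=\sigma^D/k$ at $|P|$-a.e.~point.
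\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma~\ref{lem:energy}}
Let $\eta\in\hold_c^\infty(4B;[0,1])$ equal $1$ on $3B$, and put $H\coloneqq\int\eta^4\En$, which is finite. We multiply \eqref{eq:jacobian} by $\eta^4$, integrate, and show that each term on the right-hand side is $O(H^{1/2}+1)$.

By Lemma~\ref{lem:approx} and \eqref{eq:basic},
\begin{equation}\label{eq:app}
\int\eta^2(\ell+|\sigma_M|)(|\nabla\sigma_M|+1)\lesssim H^{1/2}+1 .
\end{equation}
After one integration by parts, this controls the terms with $[s,\varpi]$, $[s,s]$ and $b\cdot\partial\varpi$. For the last of them we use that $b$ is Lipschitz.

The remaining term is $\int\eta^4J(p,\omega)=\int pJ(\omega,\eta^4)$. By \eqref{eq:system}, $\nabla\omega$ is a linear combination, with constant coefficients, of the components of $\nabla p$, $b$ and $\nabla\varpi$. The first two contributions are covered by \eqref{eq:app}. The third consists of real and imaginary parts of the integrals
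\[
\int p\,\partial_i\varpi\,\partial_j(\eta^4)=-\int\varpi\,\partial_ip\,\partial_j(\eta^4)-\int\varpi\,p\,\partial_i\partial_j(\eta^4),\qquad i,j\in\{1,2\}.
\]
The first integral on the right-hand side is again covered by \eqref{eq:app}. For the second, \eqref{eq:korn} provides a rigid motion $\varrho$ with $\|u_M-\varrho\|_{\lebe^2(4B)}\lesssim1$. We have $\varpi=\db(u_M-\varrho)-\alpha s$ and $|\nabla^2(\eta^4)|\lesssim\eta^2$. A further integration by parts gives
\[
\Big|\int\varpi\,p\,\partial_i\partial_j(\eta^4)\Big|\lesssim\int_{4B}\Big(|u_M-\varrho|\big(\eta^2|\nabla p|+|p|\big)+|\sigma_M|^2\Big)\lesssim H^{1/2}+1 .
\]
Hence $H\lesssim H^{1/2}+1$, and the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:morrey}}
Let $A=\ball(x,2r)\setminus\ball(x,r)$, let $\eta$ be a standard cut-off function between the two discs, and let $p_A$ be the mean value of $p$ on $A$. Put $S\coloneqq\sigma_M-p_A\operatorname{Id}$. Poincar\'e's inequality, Lemma~\ref{lem:energy} and $\tau\le2$ give $\|S\|_{\lebe^2(A)}\lesssim r$. Since $(\sigma_M)$ is bounded in $\lebe^4(3B)$, we also have $\int_{\ball(x,2r)}(|\sigma_M|+|\sigma_M|^2)\lesssim r$.

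Choose $\varrho$ according to \eqref{eq:korn} for $u_M$ on $A$. The norms of $\lebe^2(A)$ and $\lebe^2(\ball(x,2r))$ are equivalent on rigid motions, with absolute constants. So \eqref{eq:korn} on the disc shows that $\|u_M-\varrho\|_{\lebe^2(\ball(x,2r))}\lesssim1$. Testing $\di S=\di T_0$ with $\eta(u_M-\varrho)$, we obtain
\[
\int\eta\,S\cdot\ep(u_M)\lesssim\frac1r\|S\|_{\lebe^2(A)}\|\ep(u_M)\|_{\lebe^1(A)}+r\lesssim\int_A\ell+r .
\]
On the other hand, $S\cdot\ep(u_M)=2\beta(p-p_A)p+2\alpha\tau^2+2\ell\tau$. The left-hand side is therefore at least $2\int_{\ball(x,r)}\ell-Cr$. Thus $G(r)\coloneqq r+\int_{\ball(x,r)}\ell$ satisfies $G(r)\le C(G(2r)-G(r))$ for $r\le r_*/2$. Since $G(r_*)\lesssim1$, iteration gives the claim.\qed

\end{document}
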